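\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ve}{\varepsilon}

\title[Approximation by algebraic points]{From `almost all' to `all' in approximation by algebraic points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11J13; 11J83; 11J85}

\begin{document}

\begin{abstract}
We show that every point of $\PP^n(\C)$, at every scale, is approximated by algebraic points as well as a typical point is, up to a constant in the exponent. This proves Philippon's approximation conjecture in all dimensions, together with conjectures of Laurent--Roy and of Waldschmidt. We deduce an `almost all versus no' dichotomy for approximation by algebraic points on analytic manifolds. The proofs rest on a lower bound for the number of integer forms modulo the ideal of a variety.
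\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Our starting point is a dichotomy discovered by Kleinbock \cite{K}. For $\theta\in\R^n$ and $D\ge1$, let $\omega_D(\theta)$ be the supremum of those $v$ for which $|P(\theta)|<\|P\|^{-v}$ holds for infinitely many integer polynomials $P$ of degree at most $D$. Here and below $\|P\|$ is the sum of the absolute values of the coefficients. Thus $\omega_D(\theta)$ is the Diophantine exponent of the row of nonconstant monomials in $\theta$ of degree at most $D$, and a special case of \cite[Theorem 1.4(a)]{K} reads:

\begin{thm}\label{thm: K}
Let $\cM\subset\R^n$ be a connected analytic submanifold and $\theta_0\in\cM$. Then $\omega_D(\theta)\le\omega_D(\theta_0)$ for almost every $\theta\in\cM$.
\end{thm}

If $\cM$ lies in no real algebraic hypersurface, then $\omega_D(\theta)=\binom{D+n}{n}-1$ almost everywhere on $\cM$ by \cite[Theorem A]{KM}. By Dirichlet's Theorem no point has a smaller exponent. For small values of polynomials, then, the typical rate is guaranteed at \emph{every} point.

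\smallskip

This paper is about the companion problem, in which $\theta$ is approximated by algebraic points and the box principle gives no such guarantee. For an algebraic point $\alpha$, affine or projective, let $d(\alpha)$ be its degree over $\Q$, and let $h(\alpha)$ be $d(\alpha)$ times its absolute logarithmic Weil height.

\begin{dfn}
For $\theta\in\C^n$ and $d\ge 1$, the \emph{Koksma exponent} $\omega^*_d(\theta)$ is the supremum of those $v$ for which $|\theta-\alpha|<e^{-vh(\alpha)}$ holds for infinitely many $\alpha\in\overline\Q^n$ with $d(\alpha)\le d$.
\end{dfn}

For $n=1$, Wirsing \cite{Wi} proved that $\omega_d^*(\theta)$ grows at least linearly in $d$ for every transcendental $\theta$. For larger $n$ the expected order is $d^{1/n}$. The geometry of numbers, used as in \cite{DS}, handles points at which the lattices of polynomials are balanced. These lattices can degenerate at all large scales, however: every analytic surface lying in no rational hyperplane carries totally irrational singular vectors \cite{KMW}. The difficulty is to treat such exceptional points. Our results include the following.

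\begin{thm}\label{thm: koksma}
\begin{itemize}
\item[(a)] There is $c=c(n)>0$ such that $\omega_d^*(\theta)\ge c\,d^{1/n}$ for every $\theta\in\C^n\smallsetminus\overline\Q^n$ and every $d\ge1/c$.
\item[(b)] Let $\cM\subset\R^n$ be a connected analytic submanifold. Suppose that $\omega_d^*(\theta_0)=O(d^{1/n})$ for some non-algebraic $\theta_0\in\cM$. Then $\omega_d^*(\theta)\asymp d^{1/n}$ for almost every $\theta\in\cM$. The same conclusion holds whenever $\cM$ lies in no real algebraic hypersurface.
\end{itemize}
\end{thm}

Part (a) is a weak form of a problem that arose in transcendence theory. Roy and Waldschmidt \cite{RW} and Laurent and Roy \cite{LR1, LR2} showed that good algebraic approximations can take the place of Gelfond's criterion in proofs of algebraic independence. They constructed such approximations in transcendence degree one. Extensions to higher transcendence degree were conjectured by Laurent and Roy and by Waldschmidt; see the survey \cite{Wa}. Philippon \cite{P2, P3} conjectured a stronger statement, the \emph{approximation property}, which is required to hold at every scale. He proved it for $n\le2$, proved its analogue for subvarieties in small codimension, and linked the general case to lower bounds for Hilbert functions. Massold's preprints \cite{Ma} announce a version in all dimensions, for infinitely many degrees and with degree and height in fixed proportion. I have not checked them, and they are not used here. As far as I know, the approximation property has remained open for $n\geq3$.

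Our main theorem establishes it. In the statement, `$\dist$' is the sine of the angle between two complex lines. The degree $d(Z)$, the height $h(Z)$ and the algebraic distance $|Z|_\theta$ of a variety are defined by its Chow form, as recalled in \S\ref{prelim}.

\begin{thm}\label{thm: main}
There is $c=c(n)>0$ such that the following holds for every $\theta\in\PP^n(\C)$ and all real $\Lambda\ge\Delta\ge1/c$.
\begin{itemize}
\item[(a)] There is $\alpha\in\PP^n(\overline\Q)$ with $d(\alpha)\le\Delta^n$, $h(\alpha)\le\Delta^{n-1}\Lambda$ and
\begin{equation}\label{eq: AP}
\log\dist(\theta,\alpha)\le-c\,\big(\Delta h(\alpha)+\Lambda d(\alpha)\big).
\end{equation}
\item[(b)] For each $0\le k<n$ there is a $\Q$-irreducible variety $Z\subset\PP^n$ of dimension $k$ with $d(Z)\le\Delta^{n-k}$, $h(Z)\le\Delta^{n-k-1}\Lambda$ and
$$\log|Z|_\theta\le-c\,\Delta^k\big(\Delta h(Z)+\Lambda d(Z)\big).$$
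\end{itemize}
If $\Q(\theta)$ has transcendence degree $t\ge1$, then {\rm (a)} also holds with $t$ in place of $n$ and with $c$ depending on $\theta$.
\end{thm}

There are two ingredients. The first, Theorem \ref{thm: hilbert}, is an arithmetic counterpart of the lower bounds for Hilbert functions due to Chardin and Philippon \cite{CP} and to Walsh \cite{Wl}. Its induction over components is modelled on Walsh's, and its key step uses a valuation in the manner of Okounkov \cite{Ok}. The second is a choice of starting point for the descent by hypersurface sections that goes back to \cite{P1}. Among the varieties that are close to $\theta$ in relation to their Hilbert function, we start from one whose Hilbert function is smallest. Minimality then supplies the estimates needed at all later steps.

\smallskip

Theorem \ref{thm: main} is proved in \S\ref{count}. In \S\ref{appl} we derive Theorem \ref{thm: koksma} and the conjectures of Waldschmidt and of Laurent--Roy. Some open questions are collected in \S\ref{general}.

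\section{Counting on varieties and Theorem \ref{thm: main}}\label{count}

\subsection{Preliminaries}\label{prelim}
Unless stated otherwise, constants implied by $\ll$ and $O(\cdot)$ depend only on $n$. A \emph{variety} is a closed subvariety of $\PP^n$ that is defined and irreducible over $\Q$, and components are taken over $\Q$. We write $I(Z)$ for the prime ideal of $Z$. When a form is evaluated at a projective point, the point is represented by a vector of maximum norm one. Put
$$\rho(\beta,Z)=-\log\dist\big(\beta,Z(\C)\big)\in[0,\infty].$$

Let $Z\ne\PP^n$ have dimension $k$, and let $F(u_0,\dots,u_k)$ be its Chow form, with coprime integer coefficients of maximal absolute value $|F|$. Then $d(Z)$ is the degree of $F$ in each $u_i$, and $h(Z)=\log|F|$. Substitute $u_i=S_i\beta$, where the $S_i$ are generic skew-symmetric matrices. The largest absolute value of a coefficient of the resulting polynomial, divided by $|F|$, is $|Z|_\beta$. For $Z=\PP^n$ we put $d(Z)=1$ and $h(Z)=|Z|_\beta=0$.

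These normalized coefficients are forms in $\beta$ of degree $O(d(Z))$ and norm $e^{O(d(Z))}$, and they vanish on $Z$. Hence $|Z|_\beta=0$ for $\beta\in Z$, and
\begin{equation}\label{eq: lip}
|Z|_\theta\le e^{O(d(Z))}\big(|Z|_\beta+\dist(\theta,\beta)\big).
\end{equation}
A variety $Z$ of dimension zero is the set of conjugates $\alpha_1,\dots,\alpha_d$ of a point $\alpha$, and its Chow form is a product of linear forms. Gelfond's inequality gives
\begin{equation}\label{eq: dim0}
h(Z)=h(\alpha)+O(d),\qquad \log|Z|_\beta=\sum_j\log\dist(\beta,\alpha_j)+O(d).
\end{equation}
If $Q\notin I(Z)$ is an integer form of degree $D$, the product formula gives
\begin{equation}\label{eq: liouville}
\sum_j\log|Q(\alpha_j)|\ge-Dh(\alpha).
\end{equation}

Fix a real parameter $a\ge1$; \emph{no constant will depend on it}. Define the \emph{size} of $Z$, and its \emph{mass} in degree $D$, by
$$s(Z)=h(Z)+a\,d(Z),\qquad M_D(Z)=D^{\dim Z+1}s(Z).$$
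Let $\cB_D$ be the set of integer forms of degree $D$ with $\|P\|\le e^{aD}$, including $0$, and let $\cB'_D=\cB_D-\cB_D$.

The only substantial result quoted in this section is the metric B\'ezout theorem. The version below is \cite[Propositions 4.7 and 4.11]{Ne}, with Proposition 4.8 there in place of 4.11 when $Z=\PP^n$.

\begin{prop}\label{prop: bezout}
There is $C_0=C_0(n)\ge1$ with the following property. Let $Z$ be a variety of positive dimension, let $P\in\cB'_D\smallsetminus I(Z)$ and $\beta\in\PP^n(\C)$. Let $Z_i$ be the components of $Z\cap\{P=0\}$. Then there are integers $m_i\ge1$ such that
\begin{align*}
\sum m_is(Z_i)&\le C_0Ds(Z),\\
\sum m_i\log|Z_i|_\beta&\le\log\max\big(|Z|_\beta,|P(\beta)|\big)+C_0Ds(Z).
\end{align*}
If $(n+1)|P(\beta)|\le\dist(\beta,Z)$, the maximum may be replaced by $|Z|_\beta$.
\end{prop}

\subsection{A lower bound for the counting function}
Define
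$$\cH_D(Z)=\log\#\{\text{classes modulo $I(Z)$ of elements of }\cB_D\}.$$
Some coordinate, say $x_0$, is not in $I(Z)$. Multiplication by $x_0$ shows that $\cH_D(Z)$ is nondecreasing in $D$. Counting the multiples of $x_0^D$, and all the elements of $\cB_D$, gives
\begin{equation}\label{eq: trivial}
aD\le\cH_D(Z)\ll aD^{n+1}.
\end{equation}
Among $N\ge2$ points of a disc of radius $R$, two are at distance at most $4R/\sqrt N$. Apply this to the values at $\beta$ of representatives of the classes. We obtain, for any $\beta\in\PP^n(\C)$, a form
\begin{equation}\label{eq: box}
P\in\cB'_D\smallsetminus I(Z)\quad\text{with}\quad\log|P(\beta)|\le3aD-\tfrac12\cH_D(Z).
\end{equation}
If $\dim Z=0$, take $\beta\in Z$ and use \eqref{eq: liouville}, bounding $P$ trivially at the other conjugates. This yields
\begin{equation}\label{eq: upper0}
\cH_D(Z)\ll Ds(Z)\qquad(\dim Z=0).
\end{equation}

The next lemma says that $\cH_D(Z)$ grows at least like $D^{\dim Z+1}$, starting from any degree and uniformly in $Z$.

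\begin{lem}\label{lem: growth}
If $\dim Z=k$ and $D\ge E\ge1$, then $\cH_D(Z)\gg(D/E)^{k+1}\cH_E(Z)$.
\end{lem}

\begin{proof}
We may assume that $x_0\notin I(Z)$ and that $z_i=x_i/x_0$, $1\le i\le k$, form a transcendence basis of the function field $\Q(Z)$. The field of $k$-fold iterated Puiseux series over $\C$ in $z_1,\dots,z_k$ is algebraically closed, so $\Q(Z)$ embeds in it. (For $k=0$ this field is $\C$.) A nonzero $f\in\Q(Z)$ then has a leading term $c(f)z^{v(f)}$ for the lexicographic order, with $c(f)\in\C^*$ and $v(f)\in\Q^k$. The map
$$\nu(f)=\big(v(f),\log|c(f)|\big)\in\R^{k+1}$$
is a homomorphism on $\Q(Z)^*$. Let $\Sigma=\{0\}\times[-\log3,\log3]$. We claim that
\begin{equation}\label{eq: nonzero}
\nu(g_i)-\nu(g_j)\notin\Sigma\ \text{ for all }i\ne j\quad\Longrightarrow\quad g_1+\dots+g_r\ne0 .
\end{equation}
Indeed, among the terms with least $v(g_i)$, the absolute values of the leading coefficients differ by factors greater than $3$. The largest one therefore exceeds the sum of the others.

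Let $A\subset\Q(Z)$ be the image of $\cB_E$ under $P\mapsto P/x_0^E$, so that $\log\#A=\cH_E(Z)$. Put $A'=(A-A)\smallsetminus\{0\}$. The finite set $A'$ contains $z_1,\dots,z_k$ and $3$, so $\nu(A')$ spans $\R^{k+1}$. Choose $f_0,\dots,f_k\in A'$ maximizing $|\det(\nu(f_0),\dots,\nu(f_k))|$, and use the $\nu(f_i)$ as a basis. By Cramer's rule every point of $\nu(A')$ has all its coordinates in $[-1,1]$. Since $3\in A'$, so does every point of $\Sigma$.

For an integer $\ell\ge1$ and $\mathbf e\in\{0,\dots,\ell-1\}^{k+1}$ put $m_{\mathbf e}=\prod_i f_i^{4e_i}$. If $\mathbf e\ne\mathbf e'$ and $g,g'\in A'$, then $\nu(m_{\mathbf e}g)-\nu(m_{\mathbf e'}g')$ has a coordinate of absolute value at least $2$, and so lies outside $\Sigma$. By \eqref{eq: nonzero}, the sums
$$\sum_{\mathbf e}m_{\mathbf e}g_{\mathbf e},\qquad g_{\mathbf e}\in A,$$
are distinct for distinct families $(g_{\mathbf e})$. Each is represented by an integer polynomial in $x_1/x_0,\dots,x_n/x_0$ of degree at most $4(k+1)\ell E$ and of norm at most
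$$\ell^{k+1}(2e^{aE})^{4(k+1)\ell}\le e^{9(k+1)\ell aE}.$$
Hence $\cH_{9(k+1)\ell E}(Z)\ge\ell^{k+1}\cH_E(Z)$. The lemma follows by monotonicity in $D$.
\end{proof}

Let $J_D(Z)=\cB'_D\cap I(Z)$. Say that $Z$ is \emph{isolated in degree $D$} if it is a component of the zero set of $J_D(Z)$. This holds for all large $D$. In general, call any component $Y$ of this zero set that contains $Z$ a \emph{hull of $Z$ in degree $D$}. Then $J_D(Y)=J_D(Z)$, and therefore
\begin{equation}\label{eq: hull}
\text{$Y$ is isolated in degree $D$},\qquad\cH_D(Y)=\cH_D(Z).
\end{equation}

\begin{thm}\label{thm: hilbert}
There is $B=B(n)\ge1$ such that $M_D(Z)\le B\,\cH_D(Z)$ whenever $Z$ is isolated in degree $D$.
\end{thm}

\begin{proof}
We use descending induction on $k=\dim Z$. Let $\delta\le D$ be the least degree in which $Z$ is isolated. If a variety $Y$ strictly contains $Z$, then some element of $J_\delta(Z)$ does not vanish on $Y$. Cut $Y$ by this form, keep a component containing $Z$, and repeat. Proposition \ref{prop: bezout} gives
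\begin{equation}\label{eq: cut}
s(Z)\ll\delta^{\dim Y-k}s(Y)\qquad\text{for every variety }Y\supset Z.
\end{equation}

Suppose that $\delta=1$, which includes the case $Z=\PP^n$. Taking $Y=\PP^n$ gives $s(Z)\ll a\le\cH_1(Z)$, and Lemma \ref{lem: growth} with $E=1$ completes the proof.

If $\delta\ge2$, put $E=\delta-1$ and let $Y$ be a hull of $Z$ in degree $E$. By the choice of $\delta$ we have $\dim Y>k$. Then \eqref{eq: hull}, the induction hypothesis and \eqref{eq: cut} give
$$\cH_E(Z)=\cH_E(Y)\gg E^{\dim Y+1}s(Y)\gg E^{k+1}s(Z).$$
Again Lemma \ref{lem: growth} completes the proof.
\end{proof}

\subsection{Descent}
From now on we write $\cH$ and $M$ for $\cH_D$ and $M_D$. The components met in a descent need not be isolated in degree $D$. The following lemma isolates a condition that can be used in place of this.

\begin{lem}\label{lem: descent}
There is $\ve=\ve(n)\in(0,1]$ such that the following holds for $D$ large in terms of $n$. Let $\beta\in\PP^n(\C)$, $k\ge0$ and $H>0$, and assume that
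\begin{equation}\label{eq: hyp}
2\cH(Z)\ge\min\big(H,16\rho(\beta,Z)\big)\quad\text{for all varieties $Z$ with }\dim Z>k.
\end{equation}
Let $Y$ be a variety with $\dim Y\ge k$, $M(Y)\le BH$ and $\log|Y|_\beta\le-M(Y)$. Then there is a variety $Z$ of dimension $k$ with
$$M(Z)\ll M(Y),\qquad\log|Z|_\beta\le-\ve M(Z).$$
\end{lem}

\begin{proof}
We lower the dimension one step at a time, starting from $Y$. Suppose that $Z$ has dimension $j>k$, that $M(Z)\le C_0^{\dim Y-j}M(Y)$, and that $\log|Z|_\beta\le-\ve_jM(Z)$, where $\ve_j>0$ depends only on $n$ and $j$.

Since $j\ge1$, Lemma \ref{lem: growth} and \eqref{eq: trivial} give $\cH(Z)\gg aD^2$. For large $D$, the form $P$ of \eqref{eq: box} thus satisfies $\log|P(\beta)|\le-\cH(Z)/4$. There are two cases in \eqref{eq: hyp}.
\begin{itemize}
\item If $2\cH(Z)\ge H$, then $\log|P(\beta)|\le-H/8\le-M(Z)/(8BC_0^n)$.
\item If $2\cH(Z)\ge16\rho(\beta,Z)$, then $\log|P(\beta)|\le-\rho(\beta,Z)-\cH(Z)/8$. For large $D$ the last assertion of Proposition \ref{prop: bezout} applies.
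\end{itemize}
Put $\eta=\min\big(\ve_j,1/(8BC_0^n)\big)$. In both cases, for large $D$,
$$\sum m_i\log|Z_i|_\beta\le-\eta M(Z)+C_0D^{-j}M(Z)\le-\frac\eta2M(Z),$$
while $\sum m_iM(Z_i)\le C_0M(Z)$. So some $Z_i$, of dimension $j-1$, satisfies
$$M(Z_i)\le C_0M(Z),\qquad\log|Z_i|_\beta\le-\frac{\eta}{2C_0}M(Z_i).\qedhere$$
\end{proof}

In dimension zero, a small algebraic distance might be shared among many conjugates, none of them very close to $\beta$. This is possible only if $\cH(Z)$ is small.

\begin{lem}\label{lem: cluster}
With $\ve$ as above, there is $K_1=K_1(n)$ such that the following holds for $D$ large in terms of $n$. If $\dim Z=0$ and $\log|Z|_\beta\le-\ve M(Z)$, then $\cH(Z)\le K_1\rho(\beta,Z)$.
\end{lem}

\begin{proof}
We may assume that $\rho=\rho(\beta,Z)$ is finite. Let $Z=\{\alpha_1,\dots,\alpha_d\}$ and $\rho_j=-\log\dist(\beta,\alpha_j)\le\rho$. For large $D$, \eqref{eq: dim0} gives
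\begin{equation}\label{eq: sumrho}
\sum_j\rho_j\ge\frac\ve2Ds(Z).
\end{equation}
Since $s(Z)\ge ad$, it follows that $\rho\ge\ve aD/2$.

Assume that $\beta_0=1$ is a largest coordinate of $\beta$. Expand each $P\in\cB_D$ as
$$P=\sum_{|\mathbf i|\le D}p_{\mathbf i}\,x_0^{D-|\mathbf i|}\prod_{l=1}^n(x_l-\beta_lx_0)^{i_l},\qquad\sum_{\mathbf i}|p_{\mathbf i}|\le2^D\|P\|\le e^{2aD}.$$
Let $m\geq1$ be an integer, to be chosen in terms of $n$. There are at most $m^n$ coefficients with $|\mathbf i|<m$. Each lies in a disc that is covered by at most $(4e^{2aD+m\rho})^2$ squares of diameter $e^{-m\rho}$. The logarithm of the number of resulting boxes is at most
$$2m^n(m\rho+4aD)\le K_1\rho,\qquad\text{where }K_1=2m^n(m+8/\ve).$$

Suppose that $\cH(Z)>K_1\rho$. Then two forms that are distinct modulo $I(Z)$ fall in the same box. Their difference $Q\in\cB'_D\smallsetminus I(Z)$ has coefficients $|q_{\mathbf i}|\le e^{-m\rho}$ for $|\mathbf i|<m$. At $\alpha_j$ we have $|x_l-\beta_lx_0|\le(n+1)e^{-\rho_j}$. Estimating separately the terms with $|\mathbf i|<m$ and those with $|\mathbf i|\ge m$, we get
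$$\log|Q(\alpha_j)|\le-m\rho_j+O(aD),$$
with an implied constant independent of $m$. By \eqref{eq: liouville} and \eqref{eq: dim0}, $m\sum_j\rho_j\ll Ds(Z)$. This contradicts \eqref{eq: sumrho} if $m$ is large enough in terms of $n$.
\end{proof}

\subsection{Minimal varieties}
The constants $B$, $\ve$ and $K_1$ are now fixed. Put $K=16+3K_1$.

\begin{prop}\label{prop: main}
Let $\theta\in\PP^n(\C)$, let $a\ge1$, and let $D$ be large in terms of $n$.
\begin{itemize}
\item[(a)] If $X$ is a variety with $\log|X|_\theta\le-M(X)$, then there is a variety $Z$ of dimension zero with $M(Z)\ll M(X)$ and $\rho(\theta,Z)\gg M(Z)$.
\item[(b)] For each $0\le k<n$ there is a variety $Z$ of dimension $k$ with $M(Z)\ll aD^{n+1}$ and $-\log|Z|_\theta\gg M(Z)$.
\end{itemize}
\end{prop}

\begin{proof}
Fix $k$, taking $k=0$ for (a). Call a variety $Z$ \emph{admissible} if
$$\dim Z\ge k\quad\text{and}\quad\cH(Z)\le K\rho(\theta,Z).$$
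The space $\PP^n$ is admissible, and $\cH$ takes finitely many values. Let $H$ be its least value on admissible varieties. Then
\begin{equation}\label{eq: min}
\cH(Z)\ge\min\big(H,K\rho(\theta,Z)\big)\qquad\text{whenever }\dim Z\ge k.
\end{equation}
By \eqref{eq: hull}, a hull of an admissible variety is admissible and has the same $\cH$. So the value $H$ is attained at an admissible variety $Y$ that is isolated in degree $D$. Theorem \ref{thm: hilbert} gives $M(Y)\le BH$.

Let $\beta$ be a point of $Y$ nearest to $\theta$. Then $|Y|_\beta=0$ and
\begin{equation}\label{eq: beta}
\dist(\theta,\beta)\le e^{-H/K}.
\end{equation}
By the triangle inequality, every variety $Z$ satisfies
\begin{equation}\label{eq: triangle}
\rho(\theta,Z)\ge\min\big(H/K,\rho(\beta,Z)\big)-1.
\end{equation}
We may assume that $D\ge2K$, so that all values of $\cH$, including $H$, are at least $2K$. Then \eqref{eq: min} and \eqref{eq: triangle} imply
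\begin{equation}\label{eq: minbeta}
2\cH(Z)\ge\min\big(H,K\rho(\beta,Z)\big)\qquad\text{whenever }\dim Z\ge k.
\end{equation}
Thus Lemma \ref{lem: descent} applies to $Y$ and $\beta$. It gives a variety $Z$ of dimension $k$ with
$$M(Z)\ll H,\qquad\log|Z|_\beta\le-\ve M(Z).$$

Part (b) now follows. Indeed $H\ll aD^{n+1}$ by \eqref{eq: trivial}. Moreover \eqref{eq: lip} and \eqref{eq: beta} give $-\log|Z|_\theta\gg M(Z)$ for large $D$, because $d(Z)\le M(Z)/D$.

For (a), Lemma \ref{lem: cluster} gives $2\cH(Z)\le2K_1\rho(\beta,Z)$. Since $K>2K_1$ and $\cH(Z)>0$, this is compatible with \eqref{eq: minbeta} only if $\rho(\beta,Z)\ge H/K$. By \eqref{eq: triangle},
$$\rho(\theta,Z)\ge\frac{H}{2K}\gg M(Z).$$
It remains to show that $H\ll M(X)$. For this we may assume that $M(X)\le H$. By \eqref{eq: min}, Lemma \ref{lem: descent} applies to $X$ and $\theta$. It gives a variety $Z'$ of dimension zero with $M(Z')\ll M(X)$ and $\log|Z'|_\theta\le-\ve M(Z')$. By Lemma \ref{lem: cluster}, $Z'$ is admissible. Hence, using \eqref{eq: upper0},
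$$H\le\cH(Z')\ll M(Z')\ll M(X).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Put $a=\Lambda/\Delta$ and $D=\lfloor\Delta/C\rfloor$, where $C$ is a large constant. For a variety $Z$ of dimension $k$ we have
$$M(Z)\asymp_C\Delta^k\big(\Delta h(Z)+\Lambda d(Z)\big).$$
If $k<n$ and $M(Z)\ll aD^{n+1}$, then $d(Z)\ll D^{n-k}$ and $h(Z)\ll aD^{n-k}$. So, for $C$ large enough, part (b) follows from Proposition \ref{prop: main}(b).

For (a), apply Proposition \ref{prop: main}(a) with $X=\PP^n$, whose mass is $aD^{n+1}$. Let $\alpha$ be a point of $Z$ nearest to $\theta$, and use \eqref{eq: dim0}.

For the last assertion, let $X$ be instead the smallest variety containing $\theta$. Then $\dim X=t$, $|X|_\theta=0$ and $M(X)\le\big(h(X)+d(X)\big)aD^{t+1}$. The same argument applies, with $C$ depending on $X$.
\end{proof}

\section{Diophantine applications}\label{appl}

We identify $\theta\in\C^n$ with $(1:\theta)\in\PP^n(\C)$. Near $\theta$ the affine and projective distances are comparable.

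\subsection{Proof of Theorem \ref{thm: koksma}}
For (a), apply Theorem \ref{thm: main}(a) with $\Delta=d^{1/n}$ and let $\Lambda\to\infty$. By \eqref{eq: AP} the resulting points $\alpha$ tend to $\theta$. As $\theta$ is not algebraic, there are infinitely many of them, and so $\omega_d^*(\theta)\ge c\,d^{1/n}$.

Part (b) rests on a comparison of the two families of exponents.

\begin{prop}\label{prop: compare}
For $\theta\in\R^n\smallsetminus\overline\Q^n$, one has $\omega_E(\theta)=O(E^n)$ as $E\to\infty$ if and only if $\omega_d^*(\theta)=O(d^{1/n})$ as $d\to\infty$.
\end{prop}

\begin{proof}
Suppose that $\omega_E(\theta)\le AE^n$ for all $E$, where $A\ge1$. In particular no nonzero integer polynomial vanishes at $\theta$. Fix $d$, and put $E=\lceil Cd^{1/n}\rceil$ with $C$ large in terms of $n$. Let $\alpha$ be an algebraic point with $d(\alpha)\le d$ and $|\theta-\alpha|\le1$, and let $Z$ be its set of conjugates. Take $a=2\log(n+1)+h(\alpha)/d$. Then $\log\#\cB_E\gg aE^{n+1}$, while $\cH_E(Z)\ll aEd$ by \eqref{eq: upper0}. So some nonzero $P\in\cB'_E$ vanishes at $\alpha$. With constants depending on $\theta$ and $d$,
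$$\|P\|^{-AE^n-1}\ll|P(1,\theta)|\ll\|P\|\,|\theta-\alpha|.$$
Since $\log\|P\|\le aE+1$, we conclude that $\omega_d^*(\theta)\le(AE^n+2)E/d\ll Ad^{1/n}$.

Conversely, suppose that $\omega_E(\theta)>v$, where $v/E^n$ is large. Then there are integer forms $P$ of degree $E$, with $a=E^{-1}\log\|P\|$ arbitrarily large, such that $\log|P(\theta)|\le-vEa$. Apply Proposition \ref{prop: bezout} to $\PP^n$ and $P$. Some component $X$ of $\{P=0\}$ satisfies
$$s(X)\ll Ea,\qquad-\log|X|_\theta\gg v\,s(X).$$
So $\log|X|_\theta\le-M_D(X)$ for an integer $D\asymp v^{1/n}$ that does not depend on $P$. Proposition \ref{prop: main}(a) now gives a point $\alpha$ with
$$d(\alpha)\le d,\qquad-\log\dist(\theta,\alpha)\gg D\big(h(\alpha)+a\big),$$
where $d\asymp D^{n-1}E$. Letting $a\to\infty$, we get $\omega_d^*(\theta)\gg D$. Hence
$$d^{-1/n}\omega^*_d(\theta)\gg(D/E)^{1/n}\gg(v/E^n)^{1/n^2}.$$
If $\omega_E(\theta)/E^n$ is unbounded, then so is $\omega_d^*(\theta)/d^{1/n}$.
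\end{proof}

Now let $\theta_0$ be as in Theorem \ref{thm: koksma}(b). Proposition \ref{prop: compare} gives $\omega_E(\theta_0)=O(E^n)$. By Theorem \ref{thm: K}, almost every $\theta\in\cM$ satisfies $\omega_E(\theta)=O(E^n)$ as well. If $\cM$ lies in no real algebraic hypersurface, the same bound holds by \cite[Theorem A]{KM}. Such points $\theta$ are not algebraic, so Proposition \ref{prop: compare} and part (a) give $\omega_d^*(\theta)\asymp d^{1/n}$. \qed

\subsection{Prescribed degrees and heights}
In \eqref{eq: AP} the accuracy is measured by the degree and height of $\alpha$, and these may be far below the permitted bounds. At infinitely many scales it can be measured by the bounds themselves. This is the form conjectured by Waldschmidt; see \cite{Wa}.

\begin{cor}\label{cor: wald}
Let $\theta\in\C^n$, and suppose that $\Q(\theta)$ has transcendence degree $t\ge1$. There is $c=c(\theta)>0$ with the following property. Let $(d_\nu)$ and $(h_\nu)$ be sequences with $h_\nu\to\infty$ and
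$$1/c\le d_\nu\le h_\nu,\qquad d_\nu\le d_{\nu+1}\le2d_\nu,\qquad h_\nu\le h_{\nu+1}\le2h_\nu.$$
Then for infinitely many $\nu$ there is $\alpha\in\overline\Q^n$ with
$$d(\alpha)\le d_\nu,\qquad h(\alpha)\le h_\nu,\qquad|\theta-\alpha|\le\exp\big(-c\,d_\nu^{1/t}h_\nu\big).$$
\end{cor}

\begin{proof}
Put $\Delta_\nu=d_\nu^{1/t}$ and $\Lambda_\nu=h_\nu/\Delta_\nu^{t-1}$. Then $\Lambda_\nu\ge h_\nu^{1/t}\ge\Delta_\nu$, so $\Lambda_\nu\to\infty$. Hence infinitely many $\nu$ satisfy $\Lambda_\nu=\max_{\mu\le\nu}\Lambda_\mu$. For such a $\nu$, take $\alpha$ from the last assertion of Theorem \ref{thm: main}. Let $\mu\le\nu$ be the least index with $d(\alpha)\le d_\mu$ and $h(\alpha)\le h_\mu$.

As $\nu\to\infty$ we have $\alpha\to\theta$, so $\mu\to\infty$ by Northcott's theorem. The minimality of $\mu$ gives $d(\alpha)>d_\mu/2$ or $h(\alpha)>h_\mu/2$. Since $\Lambda_\mu d_\mu=\Delta_\mu h_\mu$, it follows that
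$$\Delta_\nu h(\alpha)+\Lambda_\nu d(\alpha)\ge\Delta_\mu h(\alpha)+\Lambda_\mu d(\alpha)\ge\tfrac12d_\mu^{1/t}h_\mu.$$
By \eqref{eq: AP}, the conclusion holds at the index $\mu$.
\end{proof}

Corollary \ref{cor: wald} is a criterion for algebraic independence. Suppose that a non-algebraic $\theta$ satisfies $-\log|\theta-\alpha|=o(d_\nu^{1/r}h_\nu)$, uniformly over $\alpha$ with $d(\alpha)\le d_\nu$ and $h(\alpha)\le h_\nu$, for sequences as above. Then $\Q(\theta)$ has transcendence degree greater than $r$.

\subsection{Approximation by subvarieties}
The next statement contains the conjecture of Laurent and Roy; see again \cite{Wa}. In contrast with Theorem \ref{thm: main}(b), it involves the ordinary distance to $Z$.

\begin{cor}\label{cor: LR}
Let $\theta\in\C^n\smallsetminus\overline\Q^n$ and $0\le k<n$. There is $c>0$ such that, for infinitely many integers $T$, some variety $Z$ of dimension $k$ satisfies
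$$h(Z)+d(Z)\le T^{n-k},\qquad\dist(\theta,Z)\le\exp(-cT^{n+1}).$$
\end{cor}

\begin{proof}
Take $a=1$, and apply Corollary \ref{cor: wald} with $d_\nu=h_\nu=\nu$ for large $\nu$. For infinitely many $\nu$ we get a variety $Z_0$ of dimension zero with $s(Z_0)\ll\nu$ and $\rho(\theta,Z_0)\gg_\theta\nu^{1+1/n}$. It suffices to find a variety $Z\supset Z_0$ of dimension $k$ with $s(Z)\ll\nu^{(n-k)/n}$, since we can then take $T$ to be a large constant times $\nu^{1/n}$.

Let $E$ be the least degree in which every hull of $Z_0$ has dimension at most $k$. No variety $Y\supset Z_0$ of dimension $l>k$ lies in the zero set of $J_E(Z_0)$. Cutting as in \eqref{eq: cut}, we obtain from any such $Y$ a variety $Z\supset Z_0$ of dimension $k$ with $s(Z)\ll E^{l-k}s(Y)$.

If $E\le\nu^{1/n}$, take $Y=\PP^n$. Otherwise take for $Y$ a hull of $Z_0$ in degree $E-1$ with $l>k$. By Theorem \ref{thm: hilbert}, \eqref{eq: hull} and \eqref{eq: upper0},
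$$E^{l+1}s(Y)\ll\cH_{E-1}(Z_0)\ll E\nu.$$
Thus $s(Z)\ll\nu E^{-k}\le\nu^{(n-k)/n}$.
\end{proof}

\section{Generalizations and open questions}\label{general}

The constant $c(n)$ produced by the proof is very small, and for $n=1$ our results do not improve on the known ones. The best constant in Theorem \ref{thm: koksma}(a) is unknown already for $n=1$, where determining it is the asymptotic form of Wirsing's problem.

\smallskip

Theorem \ref{thm: koksma}(b) concerns only the order of growth of $\omega_d^*$. It would be interesting to know whether, for a fixed $d$, the function $\omega_d^*$ is almost everywhere constant on a connected analytic manifold, as $\omega_D$ is by Theorem \ref{thm: K}.

\smallskip

For $0<k<n$ we have obtained two statements: Theorem \ref{thm: main}(b) holds at every scale for the algebraic distance, and Corollary \ref{cor: LR} holds at infinitely many scales for the ordinary distance. We do not know whether $|Z|_\theta$ can be replaced by $\dist(\theta,Z)$ in Theorem \ref{thm: main}(b). Finally, Theorem \ref{thm: hilbert} makes no reference to $\theta$, so one may expect the method to give a $p$-adic version of Theorem \ref{thm: main} as well.

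\begin{thebibliography}{KMW}

\bibitem[CP]{CP} M. Chardin and P. Philippon, \emph{R\'egularit\'e et interpolation}, J. Algebraic Geom. \textbf{8} (1999), 471--481.

\bibitem[DS]{DS} H. Davenport and W. M. Schmidt, \emph{Approximation to real numbers by algebraic integers}, Acta Arith. \textbf{15} (1969), 393--416.

\bibitem[K]{K} D. Kleinbock, \emph{An `almost all versus no' dichotomy in homogeneous dynamics and Diophantine approximation}, arXiv:0904.1614.

\bibitem[KM]{KM} D. Kleinbock and G. A. Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. \textbf{148} (1998), 339--360.

\bibitem[KMW]{KMW} D. Kleinbock, N. Moshchevitin and B. Weiss, \emph{Singular vectors on manifolds and fractals}, arXiv:1912.13070.

\bibitem[LR1]{LR1} M. Laurent and D. Roy, \emph{Criteria of algebraic independence with multiplicities and interpolation determinants}, Trans. Amer. Math. Soc. \textbf{351} (1999), 1845--1870.

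\bibitem[LR2]{LR2} M. Laurent and D. Roy, \emph{Sur l'approximation alg\'ebrique en degr\'e de transcendance un}, Ann. Inst. Fourier \textbf{49} (1999), 27--55.

\bibitem[Ma]{Ma} H. Massold, \emph{Diophantine approximation on varieties}, I--III, arXiv preprints.

\bibitem[Ne]{Ne} Yu. V. Nesterenko, \emph{Algebraic foundations}, Chapter 3 of: Introduction to algebraic independence theory, Lecture Notes in Math. \textbf{1752}, Springer, 2001.

\bibitem[Ok]{Ok} A. Okounkov, \emph{Brunn--Minkowski inequality for multiplicities}, Invent. Math. \textbf{125} (1996), 405--411.

\bibitem[P1]{P1} P. Philippon, \emph{Crit\`eres pour l'ind\'ependance alg\'ebrique}, Publ. Math. IH\'ES \textbf{64} (1986), 5--52.

\bibitem[P2]{P2} P. Philippon, \emph{Approximations alg\'ebriques des points dans les espaces projectifs, I}, J. Number Theory \textbf{81} (2000), 234--253.

\bibitem[P3]{P3} P. Philippon, \emph{Some remarks on proofs of algebraic independence}, Chapter 4 of: Introduction to algebraic independence theory, Lecture Notes in Math. \textbf{1752}, Springer, 2001.

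\bibitem[RW]{RW} D. Roy and M. Waldschmidt, \emph{Approximation diophantienne et ind\'ependance alg\'ebrique de logarithmes}, Ann. Sci. \'Ecole Norm. Sup. \textbf{30} (1997), 753--796.

\bibitem[Wa]{Wa} M. Waldschmidt, \emph{Open Diophantine problems}, Moscow Math. J. \textbf{4} (2004), 245--305.

\bibitem[Wi]{Wi} E. Wirsing, \emph{Approximation mit algebraischen Zahlen beschr\"ankten Grades}, J. Reine Angew. Math. \textbf{206} (1961), 67--77.

\bibitem[Wl]{Wl} M. N. Walsh, \emph{The polynomial method over varieties}, Invent. Math. \textbf{222} (2020), 469--512.

\end{thebibliography}

\end{document}
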